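\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{nota}[thm]{Notation}
\def\CC{\mathbb C}\def\RR{\mathbb R}\def\ZZ{\mathbb Z}\def\MM{\mathbb M}
\def\LL{\mathbb L}\def\TT{\mathbb T}\def\BB{\mathbb B}
\def\cF{\mathcal F}\def\cG{\mathcal G}\def\cP{\mathcal P}\def\cV{\mathcal V}
\def\cM{\mathcal M}\def\cC{\mathcal C}\def\cI{\mathcal I}\def\cB{\mathcal B}
\def\cR{\mathcal R}\def\cN{\mathcal N}
\def\vnat{V^\natural}\def\la{\langle}\def\ra{\rangle}
\def\ev{\operatorname{ev}}\def\Aut{\operatorname{Aut}}\def\per{\operatorname{per}}
\def\bv{\mathbf v}\def\bt{\mathbf t}\def\bu{\mathbf u}\def\bd{\mathbf d}
\def\by{\mathbf y}\def\one{\mathbf 1}

\begin{document}

\begin{center}
{\Large A moonshine path from the complex $13$-ball\\[2pt] to the moonshine module}
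\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Allcock asked for objects which are parametrized by a certain $13$-dimensional ball quotient and whose markings are permuted by the bimonster. To each point off the mirrors we attach a vertex superalgebra, defined without reference to the Leech lattice or the Monster. It contains exactly one copy of $\vnat\oplus\vnat$. The markings of this copy form the universal cover with twofold branching along the mirrors.
\end{abstract}

\tableofcontents

\section{Introduction}

Two well known coincidences connect the Monster $\MM$ with diagrams. One is McKay's labeling of the extended $E_8$-diagram by pairs of $2A$-involutions. Griess and Lam \cite{GL} explained its $3C$-node by a path through two $EE_8$-lattices which span $A_2\otimes E_8\subset E_8^3$. To reach the moonshine module $\vnat$, they exchange $E_8^3$ for the Leech lattice by a new gluing.

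The other is the Conway--Ivanov--Norton presentation of the bimonster $\MM\wr2$ by the diagram $Y_{555}$. Allcock \cite{A} found this diagram in the lattice $L=E_8^3\perp I\!I_{2,2}$, viewed as a Hermitian lattice of signature $(13,1)$ over $\ZZ[\omega]$, where $\omega=e^{2\pi i/3}$. Let $\Gamma$ be its unitary group and $\BB$ the ball of negative complex lines. Let $\BB^\circ$ be the complement of the mirrors of the roots, and put
\[
G=\pi_1^{\rm orb}(\BB^\circ/P\Gamma).
\]
A \emph{meridian} is the class in $G$ of a small loop around the image of a mirror. Let $G_2$ be the subgroup generated by the squares of the meridians. Allcock conjectured that $G/G_2\cong\MM\wr2$. The closest published result is the following; see \cite{Ba} for a recent account.

\begin{thm}[Allcock--Basak {\cite[Theorem 1.1]{AB}}]\label{AB}
The group $G/G_2$ is isomorphic to $\MM\wr2$ or to $\ZZ/2$.
\end{thm}

Allcock also asked for a \emph{reason} behind his conjecture. The points of the ball quotient should parametrize objects, and these should carry markings which the bimonster permutes \cite[\S1]{A}. An isomorphism of abstract groups does not answer this question. Our main result does.

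\begin{thm}\label{main}
The vertex superalgebras $\cV_p$ $(p\in\BB^\circ)$ constructed in Sections \ref{sec:F} and \ref{sec:V} form a $P\Gamma$-equivariant bundle with the following properties.

(i) The degree $0$ part of $\cV_p$ has exactly one graded subalgebra isomorphic to $\vnat\oplus\vnat$.

(ii) Call an isomorphism of $\vnat\oplus\vnat$ with this subalgebra a marking. The markings form a principal covering of $\BB^\circ/P\Gamma$, whose monodromy is an isomorphism
\[
G/G_2\longrightarrow\Aut(\vnat\oplus\vnat)=\MM\wr2 .
\]
\end{thm}

Thus every point of $\BB^\circ$ gives a construction of the moonshine module. The group theoretic form of Allcock's conjecture is obtained along the way. Each of the two summands of $\cV_p$ is the tensor product of $\vnat$ with a commutant. We expect this commutant to be trivial, but do not prove it.

\subsection{Compact Summary of Strategy}

\noindent{\bf Path starting in the ball:}

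\noindent point $p$ $\rightarrow$ $\ZZ_6$-orbifold $F_p$ of a lattice theory, with a differential $Q_0$ $\rightarrow$ odd twist field $S$ of weight $1$ $\rightarrow$ deformed differential, with cohomology $\cV_p$ $\rightarrow$ action of $G/G_2$ on a finite set of idempotents.

\medskip
\noindent{\bf Path starting in $E_8^3$:}

\noindent $A_2\otimes E_8$ $\rightarrow$ the three Ising vectors of the $3C$-case $\rightarrow$ three of those idempotents, permuted by an element of order $3$.

\medskip
\noindent{\bf Where the paths meet:}

\noindent $\MM\times\MM$ acts on a space of dimension less than $3\cdot196883$. The Ising vectors force two copies of the Griess algebra, and then two copies of $\vnat$.

\subsection{Details on steps}

\noindent{\bf Step I.} We construct $F_p$ and describe its variation with $p$. It is an asymmetric orbifold in the sense of \cite{NSV}. It is irrational for general $p$, so we use Segal's method of Heisenberg groups \cite{Se}; compare \cite{FMS,Po}.

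\medskip
\noindent{\bf Step II.} We deform $Q_0$ by $S$. Physically, $\cV_p$ is the chiral algebra of a $(0,2)$-model with a superpotential \cite{Wi,GKW}. Our chains imitate the string vertices of \cite{SZ,Cos}, and our variation formula is of the kind studied in \cite{RSZ}. The main point is that $S$ cancels all cohomology of weight $1$, including the classes which would measure a change of $p$.

\medskip
\noindent{\bf Step III.} On a mirror an extra $sl_3$ appears. Its weights show that meridians act on nondegenerate idempotents with order at most $2$.

\medskip
\noindent{\bf Step IV.} The configuration of \cite{GL} shows that $G/G_2$ has an element of order $3$. Theorem \ref{AB} supplies the Monster, and the theory of framed VOAs identifies $\vnat$.

\subsection{Notation and Terminology}

We give $L$ its even unimodular real form $(\ ,\ )$ of signature $(26,2)$, so that roots have norm $2$. An \emph{Ising vector} is a conformal vector which generates the simple VOA $L(\frac12,0)$. Koszul signs which play no role are written $\pm$.

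\begin{center}
\begin{tabular}{|c|l|c|}
\hline
\bf Notation&\bf Explanation&\bf In text\\ \hline\hline
$g$& the scalar $e^{\pi i/3}$; note that $1-g$ is a unit& \S\ref{bos}\\ \hline
$\cF_k$& the $g^k$-twisted bosonic sector&\S\ref{bos}\\ \hline
$H$, spin& $L_0+\bar L_0$, $L_0-\bar L_0$&\S\ref{bos}\\ \hline
$F^{an}$, $\widehat F$& $\bigcup_{t>0}e^{-tH}F$, its conjugate dual&\S\ref{bos}\\ \hline
$a,\bar a$, degree& the fermion charges, $\bar a-a$&\S\ref{fer}\\ \hline
$\cC_n$& finite dimensional complex in spin $n$&\S\ref{alg}\\ \hline
$\cV^d_n$& spin $n$, degree $d$ part of $\cV_p$&\S\ref{alg}\\ \hline
$\cI$& nondegenerate idempotents in $\cV^0_2$&\S\ref{trans}\\ \hline
$EE_8$& $\sqrt2$ times the lattice $E_8$&\S\ref{sec:3C}\\ \hline
\end{tabular}
\end{center}

\section{The orbifold $F_p$}\label{sec:F}

\subsection{The bosonic sectors}\label{bos}

A point $p\in\BB$ splits $L\otimes\RR$ into a positive part $p^\perp$ and a negative plane $p$. The form $\beta(x,y)=-(x,\omega y)$ is integral and $\Gamma$-invariant, and satisfies $\beta(x,y)+\beta(y,x)=(x,y)$.

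\begin{nota}
Let $C$ be a closed oriented $1$-manifold, and $\LL$ a local system on $C$ with fiber $L$ and structure group $\la g\ra$. Put $\TT=\LL\otimes\RR/\ZZ$. Let $\cG$ be the group of real analytic sections of $\TT$, and $\cG_\CC$ its complexification.

The Cheeger--Simons product formed with $\beta$ gives a bimultiplicative cocycle $c$ on $\cG_\CC$. If $f,f'$ extend over a surface $\Sigma$ bounded by $C$, then
\begin{equation}\label{recip}
c(f,f')=\exp\Big(-2\pi i\int_\Sigma\beta(df\wedge df')\Big).
\end{equation}
When $f$ lifts to $\LL\otimes\RR$, the commutator is $\exp(-2\pi i\int_C(f,df'))$.

On a circle with monodromy $g^k$, the group $\cG$ is the orthogonal product of a vector space of oscillators and a group $A$ of zero modes. For $k=0$ we have $A=(L\otimes\RR/\ZZ)\times L$. Otherwise $A$ is the finite group of flat sections. Since $L$ is unimodular, the commutator is a perfect pairing on $A$.

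Let $\cF_k$ be the tensor product of the Heisenberg representation of $A$ with the Fock space in which $p^\perp$ is left moving and $p$ is right moving. We write $U(f)$ for the action of $f\in\cG_\CC$ on $\cF_k^{an}$ and $\widehat\cF_k$.
\end{nota}

For $0\le k\le5$, the lowest Sugawara weights of $\cF_k$ are
\[
\Big(\frac{13k(6-k)}{72},\ \frac{k(6-k)}{72}\Big).
\]
For $k=1,\dots,5$ they have multiplicities $1,3^7,2^{14},3^7,1$. Let $\sigma_1,\sigma_5$ be lowest vectors of $\cF_1,\cF_5$. The isometry $g$ induces an operator $\hat g$ on $\cF_k$, unique up to a scalar. On $\cF_0$ we let it fix the vacuum.

A closed $1$-form with values in $\LL\otimes\CC$ is \emph{self-dual} if its $p^\perp$-part is holomorphic and its $p$-part is antiholomorphic. Let $\Sigma$ be a sphere with at least one round hole, with M\"obius parametrizations of its boundary circles, and with such a local system. Let $\cP$ be the group of sections $f$ of $\TT_\CC$ near $\Sigma$ for which $df$ is self-dual. By \eqref{recip}, $c$ is trivial on $\cP$.

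\begin{prop}\label{block}
The $\cP$-invariant vectors of $\widehat\cF(\partial\Sigma)$ form a line. This line lies in $\cF(\partial\Sigma)^{an}$ and depends smoothly on $\Sigma$ and $p$. For a disc with holes, a nonzero invariant vector, regarded as an operator from the holes to the outer circle, is injective on vectors of finite energy.
\end{prop}

The proof is in Appendix \ref{appA}. We call these operators \emph{blocks}. For the unit disc with one hole, of center $z$ and radius $r$, substitution shows that $e^{zL_{-1}+\bar z\bar L_{-1}}r^H$ is a block.

By the residue theorem, invariance under the identity component of $\cP$ says that the currents on $\partial\Sigma$ extend to an operator valued self-dual form on $\Sigma$. Hence the currents and their normally ordered products, including both stress tensors, satisfy the usual Ward identities.

Write $J,P$ for the left and right currents in one eigenspace of $g$, and $J^*,P^*$ for those in the other. There are $13$ independent $J$ and one $P$. We choose the labels so that, acting on lowest vectors of $\cF_k$ with $k\ne0$,
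\[
J(z)\sim z^{k/6-1}J_{-k/6},\qquad P(\bar z)\sim\bar z^{-k/6}P_{k/6-1}.
\]
The eigenspaces of $\hat g$ on $\cF_0$ are indexed by $\ZZ/6$, with $J$ of index $1$.

\subsection{Fermions and the field $S$}\label{fer}

Let $\Lambda=\{(a,\bar a)\in(\frac16\ZZ)^2\mid \bar a-a\in\ZZ\}$. It is free on $(0,1)$ and $\mu=(-\frac16,\frac56)$.

Take one further left boson, with current $N$, and one further right boson. Their Fock modules have highest vectors $e^{(a,\bar a)}$. The standard vertex operators have leading terms
\[
Y(e^{(a,\bar a)},z)e^{(a',\bar a')}=z^{aa'}\bar z^{\bar a\bar a'}e^{(a+a',\bar a+\bar a')}+\cdots.
\]
We shift the stress tensors so that $e^{(a,\bar a)}$ has weights $(\frac{a(a-1)}2,\frac{\bar a(\bar a-1)}2)$. Put
\[
\lambda=e^{(1,0)},\qquad\psi=e^{(0,1)},\qquad\chi=e^{(0,-1)},\qquad S=\sigma_5\otimes e^\mu .
\]
The weights of $S$ are $(\frac{65}{72}+\frac7{72},\ \frac5{72}-\frac5{72})=(1,0)$.

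\begin{prop}\label{F}
There is a space $F=F_p=\bigoplus_{\nu\in\Lambda}F_\nu$ containing $\psi J$ and $S$, in which $F_{(a,\bar a)}$ is an eigenspace of $\hat g$ on $\cF_{6a}$ tensored with the Fock module of $e^{(a,\bar a)}$. The blocks, tensored with the above vertex operators, can be normalized to give an operation on $F$ for each disc with holes. These operations are single valued, compatible with gluing, and supersymmetric for the parity $\bar a-a$. All spins in $F$ are integers.
\end{prop}

\begin{proof}
Two nearby configurations have a common refinement, obtained by gluing one-holed discs into their holes. This identifies their lines of blocks, so the lines form a local system. A composite of blocks is a block, and composition is a map of local systems. It is nonzero when the inner disc is scaled down enough, by injectivity, and hence it is always nonzero.

A block maps a product of eigenspaces of $\hat g$ into one eigenspace. The eigenspaces therefore form an abelian group. Map $\Lambda$ to this group by sending $(0,1)$ and $\mu$ to the eigenspaces of $J$ and $\sigma_5$. This defines $F$. On eigenspaces, the lines do not depend on how $\LL$ is trivialized along the boundary.

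We now have a pointed braided category with group $\Lambda$. Such a category is determined by its self-braiding, which is a quadratic form on $\Lambda$ \cite[\S3]{JS}. We must show that this form is $(-1)^{\bar a-a}$. Its value at $(0,1)$ is $-1$, by Wick's formula for $\psi J$. The monodromy between $(0,1)$ and $\mu$ is trivial, because $Y(\psi J,z)S$ begins with $z^{-1/6}\bar z^{5/6}$.

For the value at $\mu$, trivialize the associator on the free group $\ZZ\mu$, and put $S^\dagger=\sigma_1\otimes e^{-\mu}$. Let $\alpha$ and $\alpha'$ be the coefficients of $z^{-11/6}\bar z^{-5/6}\one$ in $Y(S,z)S^\dagger$ and $Y(S^\dagger,z)S$.

Apply Proposition \ref{block} to the surface reflected in the unit circle. It shows that, for $0<t<1$, the adjoint of $Y(S^\dagger,t):F_\mu\to F_0$ is a constant times a real power of $t$ times $Y(S,1/t)$. So $\la S,Y(S,1)Y(S^\dagger,t)S\ra$ has constant argument on $(0,1)$. Its leading coefficients at $0$ and $1$ are $\alpha'$ and $\alpha$, whence $\alpha/\alpha'>0$. A half turn multiplies $z^{-11/6}\bar z^{-5/6}$ by $-1$. The self-braiding is thus negative and has square $1$.

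Finally, single-valuedness makes the spin modulo $\ZZ$ additive on $\Lambda$, and $\psi J$ and $S$ have spin $1$.
\end{proof}

In sector $0$, locality with $S$ shows that $F_{(a,\bar a)}$ uses the eigenspace of index $\bar a-a$. For a sublattice $K\subset L\cap p^\perp$, the momenta in $K$ and the oscillators along $K$ span a VOA in $\cF_0$ in which products of nonzero vectors are nonzero. It is the lattice VOA $V_K$ \cite{LX}, and $\cF_k$ is a twisted module for it.

Let $Q_0$ be the zero mode of $\psi P$, and let $b_n$ be the modes of $\chi P^*$. Wick's formula gives $Q_0^2=0$ and, after scaling, $[Q_0,b_n]=\bar L_n$. The operator $Q_0$ is a derivation of degree $1$.

\begin{lem}\label{rigid}
A graded automorphism of $F$ which fixes $F_0$ pointwise and fixes $\psi P$ and $S$ is the identity.
\end{lem}

\begin{proof}
The operation $F_\nu\otimes F_{-\nu}\to F_0$ is injective, so the automorphism is a scalar on each $F_\nu$. These scalars form a character of $\Lambda$ which is trivial on a basis.
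\end{proof}

An element $\gamma\in\Gamma$ preserves $c$, and so induces an isomorphism $F_p\to F_{\gamma p}$. We normalize it by a character of $\Lambda$ so that it preserves $\psi P$ and $S$. By Lemma \ref{rigid}, this defines an action of $P\Gamma$ on the family.

\subsection{Ground states}

A \emph{ground state} is a vector killed by $\bar L_0$. Ground states of spin $n$ have $L_0=n$.

\begin{lem}\label{ground}
(i) We have $\bar L_0\ge0$, and ground states have $0\le\bar a\le1$. In particular, no ground state of degree $0$ has $a<0$.

(ii) For $a<0$ we have $H>1$, except on $\CC S$.

(iii) The ground states of spin $0$ are spanned by $\one$ and $x=\lambda\psi$. For $p\in\BB^\circ$, those of spin $1$ are spanned by
\[
\begin{array}{c|cccccccc}
&S&N&\psi J&T&T'&\lambda J^*&\psi\,\partial\lambda&S'\\ \hline
a&-\frac16&0&0&\frac16&\frac56&1&1&\frac76\\
\text{degree}&1&0&1&0&0&-1&0&-1
\end{array}
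\]
where $T=J_{-1/6}\sigma_1e^{(1/6,1/6)}$, $T'=J^*_{-1/6}\sigma_5e^{(5/6,5/6)}$ and $S'=\sigma_1e^{(7/6,1/6)}$.

(iv) If $L\cap p^\perp=0$, the ground states of spin $2$ and degree $0$ span a space of dimension less than $3\cdot196883$.
\end{lem}

\begin{proof}
Parts (i)--(iii) follow from the formulas for the weights. For $a=-\frac16,\dots,-\frac66$, the minimum of $L_0$ is at least $1,\frac53,2,2,\frac53,1$, and for $a<-1$ it exceeds $1$. The vectors $e^{(-1,0)}$ and $e^{(-1,1)}$ lie in the wrong eigenspace of $\hat g$.

For (iv), let $a=\bar a=k/6$. When $k=2,3,4$, the isometry $g$ acts on $A$ without nonzero fixed points, with order $2,3,2$. So $\hat g$ has trace of absolute value $1$ on the Heisenberg representation of $A$, and its eigenspaces have dimension at most $1094$, $5462$, $1094$. The contributions are at most
\[
\begin{array}{ll}
169+2&(k=0,6),\\
\binom{19}7+13\cdot91+26&(k=1,5),\\
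(91+13)\cdot1094&(k=2,4),\\
26\cdot5462&(k=3).
\end{array}
\]
The total is $473100$.
\end{proof}

\subsection{Variation of $p$}

Local sections of $U(13,1)\to\BB$ trivialize the family $F_p$, preserving momenta and oscillator levels. The next result is proved in Appendix \ref{appB}.

\begin{prop}\label{var}
For a tangent vector $v$ to $\BB$ there is a derivative $\delta=\delta_v$ with the properties below. It differs from the ordinary derivative by an operator $F^{an}\to\widehat F$ which preserves spin and charges, is linear in $v$, and is continuous in $p$.

(i) There is a $2$-form valued field $O$, bilinear in the left and right currents, such that $[\delta,\Psi]=\int_\Sigma\Psi(O)$ for the operation $\Psi$ of any $\Sigma$. Here $\Psi(O)$ denotes insertion of $O$.

(ii) There are $y=\psi J$ and $w=\chi J^*$, linear in $v$, such that
\[
[\delta,Q_0]=\oint y\,dz,\quad[\delta,b_n]=\oint\bar z^{n+1}w\,dz,\quad O=(\pm b_{-1}y\pm Q_0w)\,dz\,d\bar z .
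\]

(iii) Part (i) remains true when $S$ or $b_{-1}S$ is inserted at points of $\Sigma$, provided that we integrate over the angle first near these points.
\end{prop}

\section{The deformation by $S$}\label{sec:V}

\subsection{Forms on configuration spaces}

\begin{nota}
For $l\ge1$, let $X(l,m)$ be the space of the following data, modulo positive scaling: a disc $|z|\le R$; $l$ disjoint holes in its interior, with centers $z_i$ and radii $r_i$, where $z_l=0$; and $m$ marked points in the interior of the resulting surface $\Sigma$. \emph{The marked points may coincide.}

Where the marked points are distinct, define an operator valued form $\Omega$ by multiplying vertex operators according to these rules.
\begin{itemize}
\item At a marked point $z$, insert $dz\,e^{d\bar z\,b_{-1}}S$.
\item At $z_i$, insert $dz_i\,e^{d\bar z_i\,b_{-1}}r_i^{2\bar L_0}e^{d\log r_i^2\,b_0}v_i$, where the input $v_i$ has definite spin. Omit $dz_i$ for $i=l$.
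\item Apply $R^{-2\bar L_0}e^{-d\log R^2\,b_0}$ to the result.
\end{itemize}

Let $\phi$ be a homogeneous rational function of the $z_i$, with poles only where two of them coincide. For a compact, rotation invariant, semialgebraic chain $c$ (see \cite{HLTV}), put
\[
\ev(c;\phi)=\int_c\phi\,\Omega,\qquad\ev(c)=\ev(c;1).
\]

We need two variants. In $X^y(l,m)$ there is one more point, which carries $y$ in place of $S$. It may lie on $\partial\Sigma$, and for $(l,m)=(1,0)$ we allow annuli of width zero. In $X^y(0,m)$ there are no holes, and the vector $y$ is inserted at the center.
\end{nota}

The operators $Q_0$ and $b_n$ $(n\ge0)$ kill $S$ and $y$. Since $[Q_0,b_n]=\bar L_n$, we have $(d+Q_0)(\phi\Omega)=0$. Since $S$ is odd, $\Omega$ is symmetric in the marked points. We therefore take chains with rational coefficients, modulo permutations of these points.

Let $\Omega^w$ be the form obtained by inserting $w\,dz\,d\bar z$ and integrating over $\Sigma$. Proposition \ref{var} gives
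\begin{equation}\label{dOmega}
[\delta,\Omega]=\pm\int_\Sigma\Omega(y)\ \pm\ (d+Q_0)\Omega^w .
\end{equation}
Here the terms $[\delta,b_0]$ and $[\delta,b_{-1}]$ on the left are the terms in $d\Omega^w$ caused by the motion of $\partial\Sigma$.

\begin{lem}\label{stokes}
The integrals $\ev(c;\phi)$ converge and are $C^1$ in $p$. Moreover $[Q_0,\ev(c;\phi)]=\pm\ev(\partial c;\phi)$, with no contribution from collisions. Stokes' formula also holds for $\Omega^w$.
\end{lem}

\begin{proof}
Near a collision the points form nested clusters $I$, of diameters $\rho_I$. Enclose each cluster in a disc and factor $\Omega$ accordingly.

In a cluster of $k$ points, the relative $dz$ contribute $\rho_I^{k-1}$, and rescaling the fields contributes $\rho_I^{H-k}$. Each $b_{-1}$ is compensated by its relative $d\bar z$. So $\Omega$ is a composite of smooth operator valued forms, with one factor $\rho_I^{H-1}$ and at most one $d\log\rho_I$ for each cluster.

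A cluster has $a<0$. By Lemma \ref{ground}(ii), $\rho_I^{H-1}=O(\rho_I^{2\epsilon})$ for some rational $\epsilon>0$, locally uniformly in $p$. The exceptional vector $S$ could come only from a cluster $\{y,S\}$. It does not occur there, because $J$ acts on $\sigma_5$ by creation operators alone.

Thus $\Omega$ is locally a sum of terms $u\,df_1\wedge\dots\wedge df_j$, where the $f_i$ are bounded semialgebraic functions (among them the $\rho_I^\epsilon$) and $u=O(\prod\rho_I^\epsilon)$. Semialgebraic maps have boundedly many isolated points in a fiber. Hence $\int|df_1\wedge\dots\wedge df_j|$ is bounded in any semialgebraic family of chains, which gives convergence. If we cut away the part of $c$ where two points are within distance $t$, the new boundary contributes $O(t^\epsilon)$. This gives Stokes' formula.

Both $[\delta,\Omega]$ and $\Omega^w$ obey the Leibniz rule for our factorization. They therefore satisfy the same estimate, up to factors $\log\rho_I$.
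\end{proof}

The operators $\ev(c;\phi)$ map $\widehat F$ to $F^{an}$, since compact chains leave a collar at each boundary circle. If $y$ or $w$ reaches $\partial\Sigma$, they still map $F^{an}$ to $\widehat F$. No composite below contains more than one operator of the second kind.

\begin{lem}\label{glue}
If $c'$ is glued into the $i$th hole of $c$, then
\[
\ev(c\circ_ic';\phi\phi')=\pm\ev(c;\phi)\circ_i\ev(c';\phi').
\]
The integrals of $\Omega^w$ satisfy the corresponding Leibniz rule.
\end{lem}

\begin{proof}
The Ward identity for $b_0$ says that the antiholomorphic Euler field contracts to zero with $\Omega$. So on a rotation invariant chain, the scaling field contracts to zero as well. The integral over such a chain has definite spin and is scale invariant, by homogeneity. Hence it is well defined, and a varying radius $r_i$ adds no terms to the inner integral. A varying center $z_i$ adds exactly the factor $e^{d\bar z_i\,b_{-1}}$, by the Ward identity for $b_{-1}$, since $dz_i$ is already present. The two factors attached to the glued circle cancel. The same argument applies to $\Omega^w$, because $w$ has regular product with $\chi P^*$.
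\end{proof}

\subsection{Some universal chains}

We use formal sums $c=\sum_mc_m$, where $c_m$ has $m$ marked points. For $l\ge1$, the space $X(l,m)$ has the homotopy type of an $(l+m-1)$-fold iterated bundle of graphs. Rotation accounts for one circle. Therefore
\begin{equation}\label{dim}
\text{invariant cycles of dimension $>l+m-1$ bound invariant chains.}
\end{equation}
For $X^y(l,m)$ the bound is $l+m$.

\begin{lem}\label{chains}
There are invariant chains, independent of $p$, as follows.

(i) A chain $\bv$ in $X(1,\cdot)$, with $\bv_0=0$, $\dim\bv_m=2m-1$ and $\bv_1$ a circle, such that $\partial\bv+\bv\circ\bv=0$. Write $\partial_\bv c=\partial c+\bv\circ c\pm\sum_ic\circ_i\bv$ for the twisted differential.

(ii) A $\partial_\bv$-cycle $\bt$ in $X(2,\cdot)$, with $\dim\bt_m=2m+1$ and $\bt_0$ a circle.

(iii) A chain $\bu$ in $X(3,\cdot)$ with $\partial_\bv\bu=\bt\circ_2\bt\pm(12)(\bt\circ_2\bt)\pm\bt\circ_1\bt$, the signs being those of the Jacobi identity.

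(iv) A $\partial_\bv$-cycle $\bd$ in $X^y(0,\cdot)$, with $\dim\bd_m=2m$ and $\bd_0$ a point.
\end{lem}

\begin{proof}
Use induction on $m$. At each stage we must bound a cycle. In (i)--(iii), statement \eqref{dim} does this with three exceptions, and in each of these we have a $1$-cycle modulo rotation.

For $\bv_2$, the relevant $H_1$ is generated by the relative angle of the two points. Their transposition reverses it, so it vanishes modulo permutations. For $\bt_1$ and $\bu_0$, the cycle is the oriented boundary of a pair of pants.

In (iv), take the cone obtained by contracting the marked points to the center.
\end{proof}

\subsection{The vertex superalgebra $\cV_p$}\label{alg}

In each degree, let $\cM_n$ consist of the series $\sum_av_a$, with $a$ bounded above, in which $v_a\in F^{an}$ has spin $n$ and left charge $a$. Each marked point lowers $a$ by $\frac16$, so we may define
\[
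Q=Q_0+\ev(\bv),\qquad u_{(k)}v=\frac1{2\pi i}\ev(\bt;z_1^k)(u,v).
\]
By Lemmas \ref{stokes}--\ref{chains}, $Q^2=0$ and the products are chain maps. Put
\[
\cV_n^d=H^d(\cM_n,Q),\qquad\cV_p=\bigoplus_{n,d}\cV_n^d .
\]

Choose $\eta>0$ outside the spectrum of $\bar L_0$ in spin $n$. Let $\cC_n$ be the part of spin $n$ on which $\bar L_0<\eta$. It is finite dimensional. Using $b_0\bar L_0^{-1}$ on its complement, we contract $(\cM_n,Q_0)$ onto $\cC_n$.

The homological perturbation lemma gives a differential $D$ on $\cC_n$, and inverse homotopy equivalences $\iota:\cC_n\to\cM_n$ and $\pi:\cM_n\to\cC_n$. Each differs from its unperturbed version by terms which lower $a$. They are $C^1$ in $p$ near the given point, and the same formulas work with $\widehat F$ in place of $F^{an}$.

For small $\eta$, $\cC_n$ consists of the ground states at the given point. Lemma \ref{ground}(i) then shows:
\begin{equation}\label{exact}
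\text{closed ground states with $a=\bar a=0$ multiply in $\cV_p$ as they do in $F$.}
\end{equation}

\begin{thm}\label{VA}
The space $\cV_p$ is a vertex superalgebra. It vanishes in negative spin, and $\cV_0=\CC\one\oplus\CC x$. If $p\in\BB^\circ$, then $\cV_1=0$.
\end{thm}

\begin{proof}
There are no ground states of negative spin, and $\one,x$ both have degree $0$.

Evaluate Lemma \ref{chains}(iii) on three cocycles, with $\phi=z_1^iz_2^j(z_1-z_2)^k$. On the three glued chains we have $|z_2|<|z_1|$, $|z_1|<|z_2|$ and $|z_1-z_2|<|z_2|$ respectively. So the three binomial expansions of $\phi$ converge uniformly on them. Apply $\pi$. All but finitely many terms pass through negative spin and are exact, and the exact elements of $\cC_n$ form a closed subspace. We obtain the Borcherds identity in cohomology.

By \eqref{exact}, $\one_{(k)}\one=\delta_{k,-1}\one$. The Borcherds identity then shows that $Y=Y(\one,z)$ commutes with itself and satisfies $Y^2=Y$ and $Y\partial Y=0$. So $Y$ is a constant idempotent. Both $v\mapsto\one_{(-1)}v$ and $v\mapsto v_{(-1)}\one$ equal the identity plus terms which lower $a$. Hence $Y$ is the identity and the state-field map is injective. The creation axiom follows from the Borcherds identity.

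In spin $1$, the leading term of $D$ is $\oint S\,dz$. We claim that, up to nonzero factors, it acts by
\begin{equation}\label{D1}
N\mapsto S,\qquad T\mapsto\psi J,\qquad\lambda J^*\mapsto T',\qquad S'\mapsto\psi\,\partial\lambda .
\end{equation}
The first and third follow by skew symmetry from the simple poles of $N(z)S$ and $(\lambda J^*)(z)S$. For the other two, the pairing of $\sigma_5$ with $\sigma_1$ is nonzero, since it is given by the block of an annulus. The last coefficient is $-\frac16$ times this pairing. For the second, the Ward identity gives
\[
\la\one,J^*(t)\,\sigma_5(z)\,J_{-1/6}\sigma_1\ra=C\,t^{-7/6}(t-z)^{-5/6},
\]
where $C$ is a nonzero multiple of the pairing of $J^*$ with $J$. We read off the coefficient of $t^{-2}$ at infinity. By \eqref{D1} and Lemma \ref{ground}(iii), $\cC_1$ is acyclic.
\end{proof}

\subsection{Parallel transport}\label{trans}

For a tangent vector $v$, let $\hat y=\ev(\bd)$. This is a cocycle of degree $1$ in $\cM_1$.

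\begin{prop}\label{conn}
There is an operator $\Theta_v$ which is linear in $v$, continuous on all of $\BB$, and does not raise $a$, with the following property. If $Q\xi=\hat y$, then
\[
\nabla=\delta+\Theta_v\pm2\pi i\,\xi_{(0)}
\]
commutes with $Q$ and is a derivation of all the products, up to homotopy.
\end{prop}

\begin{proof}
Write $m_k$ for the $k$th product. Consider the complex of pairs $(A,(B_k))$, where $A$ is linear and the $B_k$ are bilinear, with differential
\[
(A,(B_k))\mapsto\big([Q,A],\ ([A,m_k]-[Q,B_k])\big).
\]
The pair $\kappa=([\delta,Q],([\delta,m_k]))$ is a cocycle. We must write it as a coboundary.

Compute $\kappa$ by \eqref{dOmega}. By Stokes' formula and the Leibniz rule, the terms in $w$ form the coboundary of the pair of integrals of $\Omega^w$ over $\bv$ and $\bt$. The terms in $y$ are the evaluation of
\[
(\by+s\bv,\ s\bt).
\]
Here $s$ adds a point carrying $y$ which ranges over all of $\Sigma$, and $\by$ is the circle in the annulus of width zero. This pair is a cycle in the analogous complex of chains, because $[\partial,s]$ glues $\by$ to each boundary circle.

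By Lemma \ref{chains}(iii), gluing $\bd$ into the first hole of $(\bt,\bu)$ gives another cycle in that complex. We show that the two are homologous. Their first components are homologous circles for $m=0$. For $m\ge1$, the first components have dimension $2m+1>m+1$. For all $m$, the second components have dimension $2m+3>m+2$. So \eqref{dim} and induction on $m$ give a homology.

Let $\Theta_v$ collect the operators obtained so far. What remains of $\kappa$ is the evaluation of $(\bt,\bu)$ with $\hat y$ in the first hole. This evaluation is a chain map in that argument, so it is the coboundary of the evaluation on $\xi$.
\end{proof}

Call $e\in\cV_2^0$ a \emph{nondegenerate idempotent} if $e_{(1)}e=2e$ and $1$ is not an eigenvalue of $e_{(1)}$ on $\cV^0_2$. Let $\cI=\cI_p$ be the set of these.

\begin{coro}\label{cover}
Over $\BB^\circ$, the spaces $\cV_n^d$ form $P\Gamma$-equivariant vector bundles. Along every smooth path there is a continuous transport by isomorphisms of vertex superalgebras. The sets $\cI_p$ form a finite equivariant covering, so $G$ acts on $\cI$.
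\end{coro}

\begin{proof}
Since $\cC_1$ is acyclic, $\xi$ exists and can locally be chosen continuously. Then $\pi\nabla\iota$ is a connection on $\cC_n$ along the path, and it commutes with $D$. Hence $D$ has constant rank, and the induced transport preserves the products.

The product $u_{(1)}v$ on $\cV_2^0$ is commutative, because $\cV_1=0$. So $\cI$ is the set of simple zeros of the polynomial map $e\mapsto e_{(1)}e-2e$. It is finite, and its size does not depend on $p$. Now apply the implicit function theorem.
\end{proof}

We do not need to know whether $\nabla$ is flat.

\section{The mirrors}

Let $p_0$ lie on exactly one mirror, and let $\varrho\in\Gamma$ be the complex reflection of order $3$ in that mirror. The roots orthogonal to $p_0$ form a system of type $A_2$, so $\cF_0$ contains a current algebra $sl_3$.

On $sl_3$, the involution $\hat g^3$ negates a Cartan subalgebra, so its fixed algebra is $so_3$. The element $\hat g^2$ has order $3$ and commutes with $\hat g^3$. Hence $\hat g^2=\exp(2\pi iE/3)$, where $E\in so_3$ has eigenvalues $0,\pm1$ on $\CC^3$. The eigenspace of index $1$ lies in the $5$-dimensional $so_3$-summand. Up to a common sign, $E$ has eigenvalues $1$ and $-2$ on it.

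Let $I$ be the sum of $E$ and the multiple of $N$ for which the zero mode $I_0$ kills $S$.

\begin{lem}\label{charge}
The operator $I_0$ has integer eigenvalues on $F_{p_0}$, and $\varrho$ acts as $\exp(\pm2\pi iI_0/3)$.
\end{lem}

\begin{proof}
The element $E$ has integer eigenvalues on every finite dimensional $sl_3$-module. So Lemma \ref{rigid} applies to $\exp(2\pi iI_0)$.

For one choice of sign, $\varrho$ and $\exp(\pm2\pi iE_0/3)$ act in the same way on the Heisenberg currents of $\cF_0$. They therefore differ by a character of $L$. Both commute with $\hat g$, and $1-g$ is a unit, so this character is trivial. Apply Lemma \ref{rigid} again.
\end{proof}

\begin{thm}\label{square}
The subgroup $G_2$ acts trivially on $\cI$.
\end{thm}

\begin{proof}
Let $u$ be a linear coordinate on the disc normal to the mirror at $p_0$. On this disc we use the complexes $\cC_1,\cC_2$ which consist of ground states at $p_0$.

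Let $\cC'\subset\cC_1$ be the part of degree $0$ with $a\le\frac16$. It is spanned by the $T$, $N$ and $I$. Let $\cC''$ be the part of degree $1$. It is spanned by the $\psi J$, $S$ and $\psi E'$, where $E'$ is the combination of root vectors of index $1$. Both spaces have dimension $15$.

Formula \eqref{D1} still describes the components of momentum zero. So at $u=0$, the map $D:\cC'\to\cC''$ has kernel $\CC I$, and its cokernel is spanned by $\psi E'$. It commutes with $I_0$. The eigenvalue of $I_0$ is $0$ on the kernel, and is some $j\in\{\pm1,\pm2\}$ on the cokernel.

For $u\ne0$, the root vectors acquire right moving momentum proportional to $u$. So $Q_0I$ is a multiple of $\psi E'$ of size comparable to $|u|$, and the rest of $DI$ is a multiple of $S$. It follows that $D:\cC'\to\cC''$ is invertible for small $u\ne0$, with inverse $O(|u|^{-1})$.

Now move along the circle of radius $|u|$ with unit angular speed. The tangent vector is $O(|u|)$, and so is $\hat y$. The solution $\xi_0\in\cC'$ of $D\xi_0=\pi\hat y$ is thus a bounded multiple of $I$ plus $O(|u|)$. We lift it to $\xi=\iota\xi_0+O(|u|)$ with $Q\xi=\hat y$.

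Let $s_u$ be transport through a third of a turn, followed by the power of $\varrho$ which returns to the starting point. It acts on $\cI$ as a meridian. Along a sequence $u\to0$, the operators $s_u$ converge on $\cC_1$ and $\cC_2$. By Proposition \ref{conn} and Lemma \ref{charge}, the limit is $\exp(i\theta I_0)$ plus terms which lower $a$, for a single $\theta\in\CC$.

The connection raises $a$ by at most $\frac16$, and the other vectors of degree $0$ in $\cC_1$ have $a\ge\frac56$. So $s_u$ preserves $\cC'$. It commutes with $D$, and therefore has the same determinant on $\cC'$ and $\cC''$. In the limit, this gives $e^{ij\theta}=1$, so $\theta\in\pi\ZZ$.

By Lemma \ref{charge}, all eigenvalues of $s_u^2$ on $\cV_2^0$ tend to $1$. On the span of $\cI$, the order of $s_u^2$ divides $|\cI|!$. Hence $s_u^2$ is the identity there, for small $u$ in our sequence.
\end{proof}

\section{From $A_2\otimes E_8$ to the bimonster}\label{sec:3C}

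\begin{nota}
Let $K=\{(u_1,u_2,u_3)\in E_8^3\mid u_1+u_2+u_3=0\}\cong A_2\otimes E_8$. This is a primitive rootless sublattice of $L$. From now on, fix $p$ with $L\cap p^\perp=K$, so that $p\in\BB^\circ$.

Let $h\in\Gamma$ permute the three copies of $E_8$ cyclically. It fixes $p$, and so gives an element of order $3$ in $G$. Let $M=\{(u,-u,0)\mid u\in E_8\}\cong EE_8$. By \cite{DLMN},
\[
e_M=\frac1{16}\omega_M+\frac1{32}\sum_{\alpha\in M,\ (\alpha,\alpha)=4}e^\alpha
\]
is an Ising vector, where $\omega_M$ is the Virasoro element of $V_M$.

The torus $\operatorname{Hom}(M,\CC^*)$ acts freely on the orbit of $e_M$, and $1-g$ is a unit. So this orbit contains a unique $\hat g$-fixed vector $e$. Put $e'=he$ and $e''=h^2e$.
\end{nota}

The Miyamoto involution $\tau_e$ lifts the isometry which is $-1$ on $M$ and $1$ on its annihilator \cite{GL}. It commutes with $\hat g$, so it exchanges $e'$ and $e''$. Write $(u|v)=u_{(3)}v$. Since $M\cap hM=0$,
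\begin{equation}\label{3C}
(e|e)=\tfrac14\one,\qquad(e|e')=\tfrac1{256}(\omega_M|\omega_{hM})=\tfrac1{256}\one .
\end{equation}

\begin{lem}\label{ising}
We have $e_{(n)}S=0$ for all $n\ge0$.
\end{lem}

\begin{proof}
The vector $\sigma_5$ is a highest weight vector for $e$, of weight $0$, $\frac1{16}$ or $\frac12$. It spans the top level of an irreducible twisted $V_M$-module. After conjugating by the torus, we may assume that $e=e_M$ and $\hat ge^\alpha=e^{g\alpha}$.

On $\sigma_5$, the zero mode of $\omega_M$ acts as $\frac5{18}$. By the formula for twisted vertex operators \cite{Le}, the zero mode of $e^\alpha$ acts by a scalar of absolute value
\[
6^{-(\alpha,\alpha)/2}\prod_{j=1}^5|1-g^j|^{(\alpha,g^j\alpha)/2}=\frac1{432}.
\]
The weight is therefore at most $\frac1{16}\cdot\frac5{18}+\frac{240}{32\cdot432}=\frac5{144}$. This is less than $\frac1{16}$, so the weight is $0$.
\end{proof}

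\begin{coro}\label{bi}
The vectors $e,e',e''$ give three distinct Ising vectors of $\cV_p$, and these lie in $\cI$. The group $G/G_2$ is isomorphic to $\MM\wr2$ and acts faithfully on $\cI$.
\end{coro}

\begin{proof}
By Lemma \ref{ising}, the modes of $e,e',e''$ commute with $D$. Since $D\one=0$, the subVOA which they generate consists of closed ground states. By \eqref{exact}, it maps homomorphically to $\cV_p$. The three images are distinct, by \eqref{3C}. They are nondegenerate, since no $L(\frac12,0)$-module has a vector of weight $1$.

Thus $h$ acts on $\cI$ with order $3$. By Theorem \ref{square}, $G/G_2$ is not $\ZZ/2$, so Theorem \ref{AB} identifies it. Every nontrivial normal subgroup of $\MM\wr2$ contains $\MM\times\MM$, and hence contains $h$. So the action is faithful.
\end{proof}

\section{The two moonshine modules}

We use the following standard facts \cite{Atlas,Co,FLM,Ti}. The two smallest nontrivial irreducible representations of $\MM$ have dimensions $196883$ and $21296876$. Let $W$ be the first. Up to scalars, it has a unique invariant symmetric form and a unique invariant commutative product $*$. The group preserving both is $\MM=\Aut\vnat$.

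The Griess algebra $\vnat_2=\CC\omega^\natural\oplus W$ is simple and generates $\vnat$. Each $2A$-involution has an axis $\frac1{48}\omega^\natural+w_0$, which is an Ising vector.

\begin{lem}\label{axis}
Let $\tau\in\MM$ be an involution, with eigenspaces $W^\pm$. Suppose that $0\ne w\in W^+$ acts on $W^-$ as a scalar. Then $\tau$ is of class $2A$, and $w$ is a multiple of $w_0$.
\end{lem}

\begin{proof}
Under $C_\MM(\tau)$, the space $W^+$ decomposes as $299+98280$ for class $2B$, and as $1+4371+96255$ for class $2A$. It suffices to see that no nontrivial constituent annihilates $W^-$, since then $w$ is fixed by $C_\MM(\tau)$.

For $2B$, this is visible in the multiplication table \cite{Co}. For $2A$, the constituent $4371$ contains the difference of two axes whose involutions have product $\tau$, and these axes act differently on $W^-$. If $96255$ annihilated $W^-$, an axis orthogonal to that of $\tau$ would act on $W^-$ as a scalar. Its involution would then be central in $C_\MM(\tau)$, which is false.
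\end{proof}

\begin{nota}
Write $uv=u_{(1)}v$ on $\cV_2^0$. As $\cV_1=0$, the algebra $\cV_0$ is central. The product and the invariant form $(\ |\ )$ are $\cV_0$-bilinear. Let $\cB\subset\cV_2^0$ be the $\cV_0$-subalgebra generated by $\cI$.

Transport around loops of $\BB^\circ/P\Gamma$ generates a group of automorphisms of $\cV_p$ which acts on $\cI$ as $\MM\wr2$. Its commutator subgroup fixes $\cV_0$ pointwise, since $\Aut\cV_0$ is abelian. Hence $\MM\times\MM$ acts faithfully and $\cV_0$-linearly on $\cB$. By Lemma \ref{ground}(iv) and Corollary \ref{cover}, $\dim\cV_2^0<3\cdot196883$. Therefore
\[
\cB=\cB^{\MM\times\MM}\oplus W_1\oplus W_2,
\]
where $W_i$ is a copy of $W$ for the $i$th factor.
\end{nota}

\begin{lem}
The algebra $\cV_0$ is spanned by two orthogonal idempotents $\varepsilon_1,\varepsilon_2$. We have $W_i\subset\varepsilon_i\cV_p$, and the form is nondegenerate on $W_i$.
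\end{lem}

\begin{proof}
The element $x$ acts on $W_i$ as a scalar. So the form on $W_i$ is the standard form times some $t_i\in\cV_0$, and $t_i$ is zero or an eigenvector for multiplication by $x$. Also $W_1\perp W_2$.

The vector $e-e'$ lies in $W_1+W_2$, and has norm $\frac{63}{128}\one$ by \eqref{3C}. Thus $\one\in\CC t_1+\CC t_2$. But $\one$ is not an eigenvector for $x$. So $t_1,t_2$ are nonzero eigenvectors with different eigenvalues.
\end{proof}

We now work in one summand $\varepsilon_i\cV_p$, and keep the names $e,e',e''$ for the projections. Write
\[
\varepsilon_i\cB=Z\oplus W,\qquad e=z+w,
\]
where $Z$ is the fixed part. By \eqref{3C}, $w\ne0$.

\begin{prop}\label{griess}
The space $\CC z\oplus W$ is a subalgebra isomorphic to the Griess algebra. The $\MM$-conjugates of $e$ correspond to the axes.
\end{prop}

\begin{proof}
The element $z$ acts on $W$ as a scalar $\varphi$. There are $\kappa\in\CC$ and $\zeta\in Z$ with
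\[
vv'=\kappa\,v*v'+(v|v')\zeta\qquad(v,v'\in W).
\]
On $e^\perp$, multiplication by $e$ is semisimple with eigenvalues in $\{0,\frac12,\frac1{16}\}$, and the Ising fusion rules hold \cite{M1}.

From $ee=2e$, we see that $w$ is an eigenvector of the self-adjoint operator $\Phi=\varphi+\kappa\,w*{}$ on $W$, with eigenvalue $2-\varphi$. On the hyperplane $W_0=w^\perp$, the operator $\Phi$ is multiplication by $e$. Since $w*{}$ has trace $0$,
\[
196884\,\varphi=2+\operatorname{tr}(\Phi|_{W_0})\le2+\tfrac12\cdot196882 .
\]
So $\varphi<1<2-\varphi$. It follows that $\kappa\ne0$ and $w\notin W_0$.

Both summands of $\varepsilon_i\cB=W_0\oplus(Z+\CC w)$ are invariant under $e$. If $v\in W_0$ has norm $1$ and eigenvalue $t$, then the component of $vv$ in the second summand is
\[
u_t=\zeta+(t-\varphi)\,w/(w|w).
\]
The eigenvalue $\frac1{16}$ occurs on $W_0$, with eigenvector $e'-e''$. If it were the only eigenvalue, the cubic form of $W$ would vanish on $W_0$ and so would have a linear factor. This is impossible, since $\MM$ has no orbit of at most three lines in $W$. So at least two values of $t$ occur. As $\tau_e$ fixes each $u_t$, it fixes $w$.

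Thus $\tau_e$ preserves $W$ and acts on it as an involution of $\MM$. Its $(-1)$-eigenspace is the $\frac1{16}$-eigenspace of $\Phi$. By Lemma \ref{axis}, $\kappa w=sw_0$ for some $s\ne0$. The eigenvalues of $\Phi$ on $W_0$ are then $\varphi+s(t-\frac1{24})$ for $t=0,\frac12,\frac1{16}$. The last equals $\frac1{16}$, and the other two lie in $\{0,\frac12\}$. This forces $s=1$ and $\varphi=\frac1{24}$. Rescale our identification of $W$ so that $\kappa=1$ and $w=w_0$.

By the fusion rules, $u_0$ and $u_{1/2}$ lie in the sum of $\CC e$ and the $0$-eigenspace. Hence so do $w$ and $z$, and $ez=8(z|z)e$. Comparing components gives
\[
(z|z)=\tfrac1{192},\qquad zz=\tfrac1{24}z,\qquad(w|w)=\tfrac{47}{192}.
\]
The $Z$-component of $ee=2e$ now gives $\zeta=8z$. These are the structure constants of the Griess algebra, with $\omega^\natural=48z$.
\end{proof}

\begin{prop}\label{moon}
The vertex subalgebra $V$ generated by $\CC z\oplus W$ is isomorphic to $\vnat$.
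\end{prop}

\begin{proof}
The axes are Ising vectors, and they generate $V$. Each axis $f$ commutes with $48z-f$, which has weight $0$ for $f$. So $V$ is a VOA with Virasoro element $48z$.

Take the $48$ axes of the Virasoro frame of $\vnat$ in \cite{M2}. Its structure codes are
\[
C=\{(\alpha,\beta,\gamma)\mid\alpha,\beta,\gamma\text{ even},\ \alpha+\beta+\gamma\in RM(2,4)\},\qquad D=C^\perp .
\]
Both are generated by words which occur in the Griess algebra. Indeed, $C$ is generated by its words of weight $4$, and $\vnat$ is generated by $\vnat_2$.

The simple quotient $\bar V$ of $V$ is framed by these axes. Its structure codes contain $C$ and $D$ and are orthogonal to each other, so they equal $C$ and $D$. A framed VOA whose structure codes are dual to each other is holomorphic \cite{DGH,LY2}. A holomorphic framed VOA of central charge $24$ with no vectors of weight $1$ is isomorphic to $\vnat$ \cite{LY1}. Hence $\bar V\cong\vnat$.

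It remains to lift $\bar V$ to $V$. The two code gradings give a chain
\[
L(\tfrac12,0)^{\otimes48}=U_0\subset U_1\subset\dots\subset U_{48}=\bar V,
\]
in which $U_{j+1}=U_j\oplus X_j$ is the eigenspace decomposition for an involution. Each $U_j$ is framed and hence rational \cite{DGH}, and $X_j$ is a simple current of order $2$ \cite{CM}.

The algebra $U_0$ lifts to $V$. Suppose that $U_j$ lifts. By rationality, $X_j$ lifts to a submodule. Its product with itself is a copy of $U_j$, and so is generated by a vector of weight $0$. This product is therefore the given lift of $U_j$, and $U_{j+1}$ lifts.

Now $V$ is a module for a subVOA $\vnat$ with the same Virasoro element. It is a direct sum of copies of $\vnat$, and $\dim V_0=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Proposition \ref{moon} gives a copy of $\vnat\oplus\vnat$ in $\cV_p$. Since $\vnat$ is regular and holomorphic, $\varepsilon_i\cV_p$ is the tensor product of $\vnat$ and its commutant. So the Griess algebra is an ideal of $\varepsilon_i\cV_2^0$, of codimension less than $196883$. Being simple, any other copy of the Griess algebra maps to zero in the quotient. This proves (i) at $p$, and Corollary \ref{cover} gives it everywhere.

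A marking is determined by its values on the sums of two axes, one from each summand, and these values lie in $\cI$. So the markings form a principal covering. By Theorem \ref{square}, its monodromy factors through $G/G_2\cong\MM\wr2$. The monodromy is nontrivial on $\MM\times\MM$, so it is injective. The two groups have the same order, which proves (ii).
\end{proof}

\appendix
\bigskip\centerline{\bf\Large Appendices}

\section{Existence and uniqueness of blocks}\label{appA}

We prove Proposition \ref{block}. The invariant vector will be a theta series of Gaussian vectors.

\medskip
\noindent{\bf Periods.} Let $\cN$ be the group of $f\in\cG_\CC(\partial\Sigma)$ for which $df$ extends to a self-dual form $\alpha_f$ on $\Sigma$. The pair $(\alpha_f,f)$ defines a class
\[
\per f\in H^1(\Sigma,\partial\Sigma;\TT_\CC).
\]
The kernel of $\per$ is $\cP$. Since the $\bar\partial$-equation is solvable on $\Sigma$, the map $\per$ is onto, and $\pi_0\cP=H^1(\Sigma,\LL)$. The wedge product of self-dual forms is zero. So the commutator of $q\in\cP$ with $f\in\cN$ is the Poincar\'e pairing of $[q]$ with $\per f$. This pairing is perfect.

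\medskip
\noindent{\bf A Gaussian vector.} The kernel of $H^1(\Sigma,\LL_\RR)\to H^1(\partial\Sigma,\LL_\RR)$ is symplectic. Choose a rational Lagrangian subspace $\ell$ in it. Let $\mathfrak w\subset\cN$ be the space of oscillator loops $f$ with $[\alpha_f]\in\ell_\CC$. By Riemann's bilinear relations, $\mathfrak w$ is isotropic and positive.

Use the Hodge decomposition on the compact cyclic cover which trivializes $\LL$. It shows that prescribed principal parts without residues, at the centers of the holes, belong to a unique self-dual form with class in $\ell_\CC$. Thus $\mathfrak w$ is the graph of an operator on the annihilation modes. The integral kernel of this operator is analytic beyond the holes, so its matrix entries decay exponentially. By positivity, its norm is less than $1$. Hence $\mathfrak w$ annihilates an analytic Gaussian vector.

Let $\cR$ be the product of $\mathfrak w$, the complex constants on the untwisted circles, and a maximal isotropic subgroup of $A$ on each twisted circle. This is a maximal isotropic subgroup of $\cG_\CC$. It lies in $\cN$ and contains the identity component of $\cP$. Its eigenspaces in $\widehat\cF$ have dimension at most $1$, and the Gaussian vector gives an eigenvector $v_0$.

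The group $\cP\cap\cR$ acts on $v_0$ through a character of a subgroup of $H^1(\Sigma,\LL)$. Translating $v_0$ by an element of $\cN$, we make this character trivial. Put
\[
\Psi=\sum_{q\in\cP/(\cP\cap\cR)}U(q)v_0 .
\]

\medskip
\noindent{\bf Convergence.} The sum runs over a finitely generated group. Write $q=f+n$, with $f\in\cG$ real and $n\in\cR$. Since $U(f)$ is unitary, the Weyl relations show that $\log\|U(q)v_0\|$ is an affine function of $q$ plus
\[
\pi\int_{\partial\Sigma}(\operatorname{Im}n,df)=-\frac\pi2\int_\Sigma i(\alpha_f\wedge\bar\alpha_f).
\]
The equality is Riemann's bilinear relation. It uses that $\operatorname{Im}q$ is single valued, so that $[\operatorname{Im}\alpha_f]\in\ell$. The right side is negative definite modulo torsion. So the series converges in norm, locally uniformly with its derivatives in $\Sigma$ and $p$. It is clearly $\cP$-invariant.

\medskip
\noindent{\bf Uniqueness.} Since $\ell$ is rational, $\cR/(\cP\cap\cR)=\per\cR$ is a finite extension of an algebraic torus. Take the Fourier expansion of an invariant vector under the maximal compact subgroup. Its terms are eigenvectors of $\cR$. By Poincar\'e duality, $\cP/(\cP\cap\cR)$ permutes the characters simply transitively. So an invariant vector is determined by its component along $v_0$, and $\Psi\ne0$.

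Applying this to $\Sigma$ with collars removed shows that $\Psi\in e^{-tH}\cF$ for some $t>0$.

\medskip
\noindent{\bf Injectivity.} If poles at infinity are allowed, meromorphic sections can have any finite jets at the centers of the holes. So the finite energy kernel of a block is stable under all current modes. It is therefore the Fock space tensored with a subspace of the zero mode representation, and this subspace is graded by momentum.

The group $H^1(\Sigma,\LL)$ maps onto the cohomology of the inner circles. Hence the subspace is stable under all zero modes. As the block is nonzero, the subspace is zero. \qed

\section{The variation formula}\label{appB}

We prove Proposition \ref{var}. Let $\epsilon$ be the involution of $L\otimes\RR$ which is $-1$ on $p$ and $1$ on $p^\perp$. Use a trivialization which, at the given point, is parallel for these two subbundles. A dot denotes the derivative along $v$.

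The zero mode representations do not depend on $p$. The oscillators vary by the infinitesimal isometry $\frac12\dot\epsilon\epsilon$. This is implemented by a quadratic operator $\mathsf K:\cF^{an}\to\widehat\cF$, which is a combination of
\[
\sum_{n\ne0}n^{-1}J_nP^*_n\qquad\text{and}\qquad\sum_{n\ne0}n^{-1}J^*_nP_n .
\]
Let $\delta$ be the ordinary derivative plus $\mathsf K$. Then $\delta$ commutes with $U(f)$ for each fixed loop $f$.

Let $\Psi$ be a smooth family of invariant vectors, and let $\mathbf J$ be the operator valued self-dual form. Extend $q\in\cP$ to a family, so that $\dot q$ is single valued. Differentiating the self-duality equation shows that the anti-self-dual part of $d\dot q$ is $-\frac12\epsilon\dot\epsilon\,dq$.

Now differentiate $U(q)\Psi=\Psi$. Modulo $\CC\Psi$, the vector $(U(q)-1)\delta\Psi$ is a fixed multiple of
\[
\int_{\partial\Sigma}(\dot q,\mathbf J)\Psi=-\frac12\int_\Sigma(\epsilon\dot\epsilon\,dq\wedge\mathbf J)\Psi .
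\]
Conjugation by $U(q)$ shifts $\mathbf J$ by a fixed multiple of $dq$. So for a fixed multiple $O$ of $(\epsilon\dot\epsilon\mathbf J\wedge\mathbf J)$, the vector $\Xi=\delta\Psi-\int_\Sigma\Psi(O)$ satisfies
\[
(U(q)-1)\Xi=t(q)\Psi
\]
for scalars $t(q)$. The function $t$ is additive. It is also even, because of the symmetry $-1\in\Gamma$. Hence $t=0$, and $\Xi=c(\Sigma)\Psi$ by Proposition \ref{block}.

For the operations of $F$, the scalar $c(\Sigma)$ is additive under gluing. It vanishes on concentric annuli, as we see on lowest vectors. It then vanishes on all one-holed discs, since a continuous additive function on the affine semigroup depends only on the scale factor. So $c$ depends only on the charges of the inputs.

Thus $c$ is a symmetric $2$-cocycle on the free group $\Lambda$, and so is a coboundary. We remove it by adding a scalar to $\delta$ on each $F_\nu$. The remaining freedom is $\operatorname{Hom}(\Lambda,\CC)$. We use it to arrange that $\delta S=\mathsf KS$ and $\delta(\psi P)=\mathsf K(\psi P)$. This proves (i).

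Between lowest vectors of the left currents, both $\mathsf K$ and $O$ have zero matrix elements. So by (i), the scalar factors in $Q_0=\sum\psi_{-n}P_n$ and in the $b_n$ have derivative zero. The commutators $[\delta,P_n]$ and $[\delta,P_n^*]$ are of the form $J_{-n}$ and $J^*_{-n}$, including for $n=0$. This gives the first two formulas of (ii). For the third, apply $\delta$ to $[Q_0,b_0]=\bar L_0$ and compare with (i) for an annulus.

For (iii), cut out a disc of radius $r$ around the point. The positive modes of $J$ and $J^*$ kill $S$ and $b_{-1}S$. Hence the term $\mathsf K$ on the small circle involves only creation operators, with positive powers of $r$. The same holds for the boundary terms in $y$ and $w$. All of them vanish as $r\to0$. \qed

\end{document}
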